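\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Lift}{\mathsf{L}}

\title{The trade-off between running time and separation\\ in Gaussian mixture clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $n$ points from a balanced mixture of $K$ isotropic Gaussians in $\R^d$, with $d\geq K$. For a polynomially wide range of separations $\Delta$, clustering is statistically possible but appears to be computationally hard. We quantify its cost over this whole range. For every $D\leq n/(2K)$ and for arbitrary means, we recover the partition exactly in time $\mathrm{poly}(d)\,n^{O(D)}$ once $\Delta^2$ exceeds
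\[
1+\bigg[\Big(\sqrt{\frac{dK^2}{n}}+\frac{K}{(nD)^{1/4}}\Big)\wedge\sqrt{\frac dD}\,\bigg]
\]
by a polylogarithmic factor. Conversely, polynomials of degree $D$ fail when $\Delta^2\geq1$ is below a small constant times the term in brackets. For $D=1$ this is the rate conjectured by Carpentier and Verzelen, and for $D\asymp n/K$ it is the statistical threshold, up to logarithms. Above the spectral threshold, the exponent of the running time is $K^4/(n\Delta^8)$. At that threshold it jumps by a factor $d/K$.
\end{abstract}

\section{Introduction}

How far apart must the components of a Gaussian mixture be for its sample to be clustered? The answer depends on the available computing time. This paper describes that dependence, from polynomial time to the point where more time stops helping.

\paragraph{Set-up.} The data are the rows of a matrix $Y\in\R^{n\times d}$,
\begin{equation}\label{eq:model}
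Y_i=X_i+Z_i,\qquad X_i=\mu_{k^*(i)},\qquad i=1,\dots,n,
\end{equation}
where the $Z_i$ are independent $\mathcal N(0,I_d)$ vectors. Both the means $\mu_1,\dots,\mu_K$ and the labels $k^*:[n]\to[K]$ are unknown, and we want the partition of $[n]$ induced by $k^*$. The mixture is \emph{balanced} if each group has at least $n/(2K)$ points. Its separation is $\Delta_*=\min_{k\neq l}\|\mu_k-\mu_l\|$.

\subsection{State of the art}

All the rates in this subsection are given up to polylogarithmic factors.

\paragraph{Unlimited time.} Clustering is possible when $\Delta_*^2$ is above $1+\sqrt{dK/n}$, and impossible below \cite{RV17,EGV24}. Exact minimization of the $K$-means criterion attains this threshold.

\paragraph{High dimension ($n\leq dK$).} Lesieur et al.\ \cite{Les16} predicted that efficient methods stop at the spectral threshold $\sqrt{dK^2/n}$. Even, Giraud and Verzelen \cite{EGV24,EGV25} proved that polynomials of logarithmic degree fail below $\sqrt{dK^2/n}\wedge\sqrt d$. For $n\leq dK$, spectral and distance-based methods attain this rate.

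\paragraph{Moderate dimension ($n\geq dK$).} Here the same methods need $\Delta_*^2\geq\sqrt{d\wedge K}$. The iterated tensor projections of Liu and Li \cite{LL22} work at polylogarithmic separation, provided that $n$ is a large unspecified power of $dK$. For $d\geq K$, Carpentier and Verzelen \cite{CV26a} found a second barrier: when the means are random orthogonal vectors and their opposites, polynomials of logarithmic degree fail below $(K/n^{1/4})\wedge\sqrt K$. They matched this rate for the same prior with $d=K$. Their later papers \cite{CV26b,CV26c} study $K\gg d$, for means built from a code and for Gaussian means, again with a focus on polylogarithmic degree.

\subsection{Open problems and our contribution}

\paragraph{Open problems.} These works leave two questions.
\begin{enumerate}
\item Are the known barriers the only ones? Conjecture~1 of \cite{CV26a} asserts that, for $d\geq K$, they describe the polynomial-time threshold for all configurations of means.
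\item How hard is the hard phase? A threshold for polynomial time does not tell us what it costs to go below it. The condition in \cite[Theorem~1]{CV26a} loses a large power of the degree, so it does not identify this cost, even for orthogonal means.
\end{enumerate}

\paragraph{Main contribution.} We answer the second question, and the first is the end point of the answer. For $d\geq K$ and $1\leq D\leq n/(2K)$, put
\begin{equation}\label{eq:rate}
\Delta_D^2:=\Big(\sqrt{\frac{dK^2}{n}}+\frac{K}{(nD)^{1/4}}\Big)\wedge\sqrt{\frac dD}\ .
\end{equation}
Theorem~\ref{thm:UB} shows that every balanced mixture can be clustered in time $\mathrm{poly}(d)\,n^{O(D)}$ when $\Delta_*^2$ exceeds $1+\Delta_D^2$ by a polylogarithmic factor. Nothing is assumed on the geometry of the means. Theorem~\ref{thm:LB} shows that polynomials of degree $D$ fail at a small constant multiple of $\Delta_D^2$. That bound has no logarithmic loss, and $D$ may be polynomially large.

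Solving for $D$ gives the degree that is necessary at separation $\Delta$, and also the exponent of a running time that is sufficient. Up to logarithmic factors, both equal
\begin{equation}\label{eq:Dstar}
D^*=\begin{cases}
K^4/(n\Delta^8)&\text{above the spectral threshold,}\\
d/\Delta^4&\text{between the statistical and the spectral thresholds.}
\end{cases}
\end{equation}
The first line accounts for most of the work, on both sides.

\subsection{Low-degree polynomial framework}

As in \cite{EGV24,EGV25,CV26a}, we put a prior on the means and labels and try to estimate $x=\mathbf 1\{k^*(1)=k^*(2)\}$. Following Schramm and Wein \cite{SW22}, define
\[
\Corr_{\leq D}:=\sup_{\deg f\leq D}\frac{\E[xf(Y)]}{\sqrt{\E[f(Y)^2]}},
\qquad\text{so that}\qquad
\inf_{\deg f\leq D}\E[(f(Y)-x)^2]=\frac1K-\Corr_{\leq D}^2 .
\]
Constant polynomials already give $\Corr_{\leq 0}^2=1/K^2$, while useful clustering corresponds to the order $1/K$. We say that degree $D$ \emph{fails} if $\Corr^2_{\leq D}\leq2/K^2$. Degree $D$ is the usual proxy for running time $n^{D}$, up to logarithms in the exponent \cite{Hop18,DKWB24}. This correspondence is a heuristic. We use it to compare our two theorems, and not to prove them.

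\subsection{Further related literature}

\paragraph{Subexponential trade-offs.} Trade-offs between signal and time are known for random constraint satisfaction and tensor PCA \cite{RRS17,BGL17,WEM19,Has20}, for sparse PCA \cite{DKWB24}, and for the decomposition of random tensors \cite{TD26}. We borrow the idea of lifting a matrix to many copies of the underlying space from the Kikuchi hierarchy \cite{WEM19}, its bosonic form \cite{Has20}, and symmetric extensions \cite{DPS04}. The search over small subsets in Section~\ref{sec:subsets} is in the spirit of \cite{DKWB24}. The new difficulty here is that the $K$ components are arbitrary.

\paragraph{Other tools.} Building the span of high tensor powers one factor at a time is due to Liu and Li \cite{LL22}; see also \cite{DK24}. Our rounding is related to the Gaussian reweighting of \cite{BKS15} and to conditioning on local measurements \cite{BH13}. Exponential shifts come from \cite{MPX13}. The lower bound combines the Jucys--Murphy expansion of the orthogonal Weingarten function \cite{ZJ10}, inverse Wishart moments \cite{Mat12}, and the polymer equations of Gruber and Kunz \cite{GK71}.

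\subsection{Organization of the manuscript}

Section~\ref{sec:main} contains the results, and Sections~\ref{sec:overLB} and~\ref{sec:overUB} the main steps of their proofs. After a discussion in Section~\ref{sec:disc}, the proofs are given in Sections~\ref{sec:proofLB} and~\ref{sec:proofUB}, with two lemmas left to the appendix. The letter $C$ denotes numerical constants whose value may change. The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices, and $\widetilde O$ hides fixed powers of $\log n$.

\section{Model and main results}\label{sec:main}

\paragraph{Two priors.} For the lower bound, the labels $k^*(i)$ are independent and uniform on $[K]$, and $X_i=\varepsilon_i\mu_{k^*(i)}$ with independent uniform signs $\varepsilon_i$. There are thus $2K$ groups, which only affects constants. The means follow one of two laws.
\begin{itemize}
\item \emph{Orthogonal prior:} $\mu_k=\Delta Oe_k$, with $O$ uniform on the orthogonal group. This is the prior of \cite{CV26a}, and $\Delta_*=\sqrt2\Delta$.
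\item \emph{Gaussian prior:} the $\mu_k$ are independent $\mathcal N(0,\Delta^2I_d/d)$. Then $\Delta_*\geq\Delta$ with probability at least $1-CK^2e^{-d/C}$.
\end{itemize}

\begin{theorem}[Low-degree lower bound]\label{thm:LB}
There is a numerical constant $C$ with the following property. Let $n\geq2$, $d\geq K\geq2$, $\Delta\geq1$ and $D\geq1$. Set
\[
\theta=C\Delta^4\Big(\frac DK+\frac{\sqrt{nD}}{K^2}\Big)\ \text{ for the orthogonal prior},\qquad
\theta=C\Delta^4\Big(\frac Dd+\frac{n}{dK^2}\Big)\ \text{ for the Gaussian prior}.
\]
If $\theta<1$, then $\Corr_{\leq D}^2\leq K^{-2}(1-\theta)^{-1}$.
\end{theorem}

\begin{corollary}
There is a numerical $c'>0$ such that, if $d\geq K$ and $1\leq\Delta^2\leq c'\Delta_D^2$, then degree $D$ fails under one of the two priors.
\end{corollary}

\begin{proof}
If $D\geq n/K^2$, then $\Delta_D^4=d/D$ and the Gaussian prior has $\theta\leq2C\Delta^4D/d$. If $D<n/K^2$, the two values of $\theta$ are at most $2C\Delta^4\sqrt{nD}/K^2$ and $2C\Delta^4n/(dK^2)$. In both cases one of the priors has $\theta\leq8C\Delta^4/\Delta_D^4$.
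\end{proof}

\paragraph{Matching upper bound.} Running times count operations on real numbers, including Gaussian sampling and eigendecomposition. The algorithms are given $K$, $D$ and a lower bound $\Delta$ on the separation.

\begin{theorem}[Clustering in time $n^{O(D)}$]\label{thm:UB}
There is a numerical constant $c$ such that the following holds with $L_n=(c\log n)^c$. Let $n\geq2K\geq4$, and let $d,D\geq1$ be integers. Consider any balanced mixture~\eqref{eq:model} with $\Delta_*\geq\Delta$. Assume either
\begin{equation}\label{eq:condA}
\Delta^2\geq L_n\bigg[1+\sqrt{\frac{(d\vee K)K^2}{n}}+\Big(\frac{K^3(d\wedge K)}{nD}\Big)^{1/4}\bigg],
\end{equation}
or
\begin{equation}\label{eq:condB}
\Delta^2\geq L_n\big[1+\sqrt{d/D}\big]\qquad\text{and}\qquad D\leq n/(2K).
\end{equation}
Then a randomized algorithm running in time $\mathrm{poly}(d)\,n^{O(D)}$ recovers the partition exactly, with probability at least $1-1/n$.
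\end{theorem}

For $d\geq K$, the smaller of the two brackets is $1+\Delta_D^2$. In particular, the case $D=1$ is Conjecture~1 of \cite{CV26a}. The next statement is the precise form of~\eqref{eq:Dstar}.

\begin{corollary}
Let $d\geq K$ and $n\geq 2K\geq4$, and let $c'>0$ be a small numerical constant. Define $D^*$ in the following two cases.
\begin{itemize}
\item[(a)] If $\Delta^2\geq2L_n(1+\sqrt{dK^2/n})$, let $D^*=K^4/(n\Delta^8)$.
\item[(b)] If $4L_n(1+\sqrt{dK/n})\leq\Delta^2\leq c'\sqrt{dK^2/n}$, let $D^*=d/\Delta^4$.
\end{itemize}
Every balanced mixture with $\Delta_*\geq\Delta$ can be clustered in time $\mathrm{poly}(d)\exp(\widetilde O(1+D^*))$. Every degree $D\leq c'D^*$ fails, under the orthogonal prior in case (a) and the Gaussian prior in case (b).
\end{corollary}

\begin{proof}
Use~\eqref{eq:condA} with $D=\lceil16L_n^4D^*\rceil$ in case (a), and~\eqref{eq:condB} with $D=\lceil4L_n^2D^*\rceil$ in case (b). The lower bounds follow from Theorem~\ref{thm:LB}, because $\Delta^4\geq K^3/n$ in case (a).
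\end{proof}

\section{Proof overview for the lower bound}\label{sec:overLB}

Under the orthogonal prior we may take $d=K$. Indeed, write $\mu_k=\Delta UO'e_k$, where $U$ is a uniform orthogonal matrix of size $d$ and $O'$ is an independent one acting on the first $K$ coordinates. Condition on $U$ and on the last $d-K$ coordinates of the vectors $U^TY_i$, which are pure noise. A polynomial of $Y$ then becomes a polynomial of a $K$-dimensional instance, of no larger degree.

We therefore work in dimension $p$, where $p=K$ for the orthogonal prior and $p=d$ for the Gaussian prior. Put $a^2=\Delta^2/p$. Since $\theta<1$ and $\Delta\geq1$, we may assume that $2D\leq p$. For $t\in\R^{n\times p}$ with rows $t_i$, consider the power series
\[
F(t):=\frac{\E[xe^{\langle t,X\rangle}]}{\E[e^{\langle t,X\rangle}]}=\sum_{\alpha\in\mathbb N^{n\times p}}\kappa_\alpha\frac{t^\alpha}{\alpha!}.
\]
Theorem~2.2 of \cite{SW22} states that
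\begin{equation}\label{eq:SW}
\Corr_{\leq D}^2\leq\sum_{|\alpha|\leq D}\kappa_\alpha^2/\alpha!\ .
\end{equation}
All the series below are taken modulo terms of degree larger than $D$ in $t$.

\subsection{Multigraph formalism}

A \emph{graph} is a multigraph on $[n]$ in which all degrees are even. Loops are allowed and count twice. We write $V(G)$ for the set of non-isolated vertices, $v(G)$ for its size, $m(G)$ for the number of edges, and $c(G)$ for the number of components that contain an edge. Note that $v(G)\leq m(G)$. Only graphs with $m(G)\leq D/2\leq p/4$ will occur. Identifying the vertices $1$ and $2$ of $G$ gives a graph $\bar G$.

Put $g_{ij}=a^2\langle t_i,t_j\rangle$ for $i<j$ and $g_{ii}=a^2\|t_i\|^2/2$. If $G_{ij}$ are the edge multiplicities, let $g^G=\prod_{i\leq j}g_{ij}^{G_{ij}}$ and $G!=\prod_{i\leq j}G_{ij}!$.

Let $\delta\in(2\mathbb N)^n$ have sum $2m$, and attach $\delta_i$ half-edges to each vertex $i$. A pairing $\pi$ of the half-edges defines a graph, and we apply functions of graphs directly to $\pi$. It also defines a tensor $\mathsf v_\pi\in(\R^p)^{\otimes2m}$ by $\langle\mathsf v_\pi,\bigotimes_hz_h\rangle=\prod_{\{h,h'\}\in\pi}\langle z_h,z_{h'}\rangle$. The Gram matrix of these tensors is
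\[
\Gamma_p(\pi,\pi')=p^{\#\{\text{cycles of }\pi\cup\pi'\}} .
\]
We use this formula for negative $p$ as well. We show in Section~\ref{sec:walks} that $\Gamma_p$ is invertible for $|p|>2m-2$. A graph with degrees $\delta$ arises from $\delta!/(G!\,2^{\#\text{loops}})$ pairings. Hence, for any function $f$ of graphs,
\begin{equation}\label{eq:convert}
\frac{a^{2m}}{\delta!}\Big\langle\sum_\pi f(\pi)\mathsf v_\pi,\bigotimes_it_i^{\otimes\delta_i}\Big\rangle=\sum_{G\text{ with degrees }\delta}f(G)\frac{g^G}{G!}.
\end{equation}

\begin{lemma}\label{lem:mgf}
We have $\E[e^{\langle t,X\rangle}]=\sum_G\phi(G)g^G/G!$ and $\E[xe^{\langle t,X\rangle}]=K^{-1}\sum_G\phi(\bar G)g^G/G!$. Here, for a pairing $\pi$ whose graph has $m$ edges and $v$ vertices,
\[
\phi(\pi)=K^{c(\pi)-v}\ \text{ (Gaussian prior)},\qquad
\phi(\pi)=K^m\sum_{\pi'}\Gamma_K^{-1}(\pi,\pi')K^{c(\pi')-v}\ \text{ (orthogonal prior)}.
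\]
\end{lemma}

\subsection{Connected weights and the coefficients of $F$}

Under the orthogonal prior, $\phi$ is not multiplicative over components. We define its connected part $\psi$ on non-empty graphs, recursively, by
\begin{equation}\label{eq:psi}
\phi(G)=\sum_{\{\gamma_1,\dots,\gamma_r\}}\psi(\gamma_1)\cdots\psi(\gamma_r).
\end{equation}
The sum runs over all the ways of grouping the components of $G$ into non-empty graphs. Under the Gaussian prior, $\psi(G)=K^{1-v(G)}$ if $c(G)=1$, and $\psi(G)=0$ otherwise.

\begin{proposition}\label{prop:psi}
Under the orthogonal prior, a graph with $1\leq m\leq K/4$ edges satisfies
\[
|\psi(G)|\leq C^mK^{c(G)-v(G)}(4m/K)^{2(c(G)-1)}.
\]
\end{proposition}

Let $u(G)=|V(G)\setminus\{1,2\}|$, and let $q(G)$ count the components of $G$ that contain an edge and avoid $\{1,2\}$.

\begin{proposition}\label{prop:b}
We have $F=K^{-1}\sum_Gb(G)g^G/G!$, where $b(\emptyset)=1$ and, for $G$ with $m\geq1$ edges and degrees $\delta$,
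\[
|b(G)|\leq C^mK^{-u(G)}m^{q(G)}\sqrt{\delta!}\ .
\]
Under the Gaussian prior, $b(G)=0$ whenever $q(G)>0$.
\end{proposition}

\paragraph{Proof idea.} A direct bound on a cumulant of order $m$ loses a factor like $m!$, and with it the dependence on $D$. Proposition~\ref{prop:b} loses only $\sqrt{\delta!}$, which cancels against the denominator in~\eqref{eq:SW}, and $m^{q(G)}$, which is offset by the rarity of disconnected graphs. In the resulting sum, each edge contributes about $m\Delta^4/p$, and $u$ vertices contribute $(n/K^2)^u/u!$. Under the orthogonal prior, vertices of degree two carry no information, as observed in \cite{CV26a}. This forces $u\leq m/2$ and produces the term $\sqrt{nD}$.

\section{Proof overview for the upper bound}\label{sec:overUB}

We describe the algorithm for Condition~\eqref{eq:condA}. Let $\Lambda=\lceil C_0\log n\rceil$, with $C_0$ a large numerical constant, and set
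\[
\eta=\frac1{4\Lambda},\qquad K_1=\Lambda^9K,\qquad
N(s)=K^2\Big[1+s^2(d\vee K)+\frac{sd}K+\frac{s^4K(d\wedge K)}D\Big].
\]
\emph{With high probability} (w.h.p.) means with probability at least $1-e^{-\Lambda/C}$, where $C$ does not depend on $C_0$. For $C_0$ large, we may take union bounds over $(n\Lambda)^{O(1)}$ such events. In this section we assume that
\begin{equation}\label{eq:standing}
d\leq n\qquad\text{and}\qquad n\geq\Lambda^{c_1}K^2,
\end{equation}
where $c_1$ is a large numerical constant. Section~\ref{sec:conclusion} removes this assumption. A value of a random variable is \emph{heavy} if it has probability at least $1/(2K)$.

\subsection{Finding a small subspace of a tensor product}

The running time is spent in the following step.

\begin{proposition}\label{prop:pair}
Let $s\in(0,1]$, let $E$ be a Euclidean space of dimension at most $K_1$, and let $E'=\R^d$. Let $(y,z)\in E\times E'$ be random, with $\|y\|,\|z\|\leq1$. One draw consists of $y+\xi$, $y+\xi'$, $z+\zeta$ and $z+\zeta'$. Given $(y,z)$, the four noise vectors are independent and centered with covariance matrices $\preceq sI$, the vector $\xi'$ is distributed as $\xi$, and $\zeta'$ as $\zeta$.

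From $\widetilde O(N(s))$ independent draws, one can compute in time $n^{O(D)}$ a subspace $V\subset E\otimes E'$ such that, w.h.p., $\dim V\leq K_1$ and $\operatorname{dist}^2(y\otimes z,V)\leq\eta$ for every heavy value $(y,z)$.
\end{proposition}

\paragraph{Proof idea.} Let $M$ be the second moment matrix of $y\otimes z$. When $d\approx K$, estimating $M$ to accuracy $1/K$ in spectral norm takes about $s^4K^4$ draws. We estimate instead the lift of $M$ to $D$ copies of each factor. This saves a factor $D$, but it controls the error only on product vectors, so that we cannot simply take leading eigenvectors.

We therefore proceed in rounds, each of which captures a part of every heavy vector. Many rounds are needed when $M$ has large eigenvalues. To pay for them, we split $E$ and $E'$ according to the size of the second moments of $y$ and $z$. Blocks that need many rounds then have small dimension, and the two effects cancel.

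\subsection{From subspaces to clusters}

Applied $\Lambda$ times, Proposition~\ref{prop:pair} gives a small subspace that nearly contains $z^{\otimes\Lambda}$, for all heavy $z$ of norm close to one. Rounding this subspace gives the next result.

\begin{proposition}\label{prop:list}
Let $s\in(0,1]$ and let $z$ be a random vector in the unit ball of $\R^d$. One draw consists of $2\Lambda$ vectors that are, given $z$, independent with law $\mathcal N(z,\frac s{2\Lambda}I_d)$. From $\widetilde O(N(s))$ independent draws, one can compute in time $n^{O(D)}$ a list $\mathcal U$ of at most $n$ vectors such that, w.h.p., every heavy value $z$ with $\|z\|^2\geq1-\eta$ is within distance $1/2$ of $\mathcal U$.
\end{proposition}

Arbitrary means may have structure at many scales. We maintain a set of centers such that each mean is within distance $R$ of a center. We subtract a nearby center from each observation and apply Proposition~\ref{prop:list} to the rescaled residuals. This supplies better centers for the means whose distance is close to $R$, so that $R$ decreases. After polylogarithmically many stages, $R\leq\Delta/20$ and the partition can be read off.

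\section{Discussion}\label{sec:disc}

\paragraph{The role of the spectral threshold.} It was shown in \cite{CV26a} that the spectral threshold need not be the boundary of the easy phase. By~\eqref{eq:Dstar}, it remains a transition inside the hard phase. There, the exponent $D^*$ is of order $K/\Delta^4$ just above it and $d/\Delta^4$ just below it. For $d=K$ and polylogarithmic separation, the exponent grows as $K^4/n$ when $n$ goes down from $K^4$ to $K^3$. It then stays of order $K$ until the statistical limit $n\approx K^2$.

\paragraph{More groups than dimensions.} Theorem~\ref{thm:UB} also applies when $d<K$. With $D=1$, it shows that $n\geq K^3d$ suffices at polylogarithmic separation for all configurations of means, as conjectured in \cite{CV26c}. We do not claim that~\eqref{eq:condA} is optimal for $d\ll K$, and the trade-off in that regime is left open.

\paragraph{Scope.} Theorem~\ref{thm:LB} is unconditional, but it concerns polynomials only. Our algorithms are not polynomials of degree $D$, so the two theorems match in the sense of the correspondence between degree and time. We have not optimized the power of $\log n$ in Theorem~\ref{thm:UB}.

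\section{Proof of the low-degree lower bound}\label{sec:proofLB}

\subsection{Proof of Lemma~\ref{lem:mgf}}

Because of the signs, the tensor $\E\bigotimes_iX_i^{\otimes\delta_i}$ vanishes unless all $\delta_i$ are even. In that case the signs cancel. The labels are constant on each component of $\pi$ with probability $K^{c(\pi)-v}$. For the Gaussian prior, Wick's formula then shows that the tensor equals $a^{2m}\sum_\pi\phi(\pi)\mathsf v_\pi$.

For the orthogonal prior, the tensor is invariant under the orthogonal group, so it lies in the span of the $\mathsf v_\pi$. Its inner product with $\mathsf v_{\pi'}$ is $\Delta^{2m}K^{c(\pi')-v}$. Inverting $\Gamma_K$ gives $a^{2m}\sum_\pi\phi(\pi)\mathsf v_\pi$ again. The first formula follows from~\eqref{eq:convert}.

Given $x=1$, an event of probability $1/K$, we have $X_2=\pm X_1$. The same computation then applies with the half-edges of $2$ attached to $1$. This gives the second formula. \qed

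\subsection{Proof of Proposition~\ref{prop:psi}}\label{sec:walks}

\paragraph{Step 1: expansion in walks.} Represent $G$ by the pairing $\pi=\{\{1,2\},\dots,\{2m-1,2m\}\}$, after numbering its half-edges. Permutations of $[2m]$ act linearly on formal combinations of pairings. Let $J_k$ be the sum of the transpositions $(h\ \,2k-1)$ over $h\leq2k-2$. We recall the identity \cite{ZJ10}
\begin{equation}\label{eq:JM}
\Gamma_p\pi=(p+J_m)\cdots(p+J_1)\pi .
\end{equation}
It follows by induction. Every pairing of $[2k]$ is obtained in exactly one way from a pairing of $[2k-2]$, by adding $\{2k-1,2k\}$ and then applying either nothing or one transposition of $J_k$. The first option creates one more cycle with $\pi$, and the second does not.

For $|p|>2m-2$, each factor in~\eqref{eq:JM} is inverted by an absolutely convergent geometric series. As $\Gamma_p$ commutes with permutations, it is invertible and
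\begin{equation}\label{eq:walk}
p^m\Gamma_p^{-1}\pi=(1+J_1/p)^{-1}\cdots(1+J_m/p)^{-1}\pi=\sum_\omega(-p)^{-|\omega|}\,\omega\pi .
\end{equation}
Here a \emph{walk} $\omega$ consists, for each $k$, of a finite sequence of transpositions from $J_k$, and $|\omega|$ is their total number. Write $c=c(G)$, $v=v(G)$ and $s(\omega)=|\omega|+c-c(\omega\pi)$. Then
\[
\phi(G)=K^{c-v}\sum_\omega(-1)^{|\omega|}K^{-s(\omega)}.
\]

Say that a transposition links the components of $G$ that contain its two half-edges. A walk thus groups the components into classes. It is the same thing as a family of walks, one for each class with the induced numbering, each linking its whole class. Its weight is the product of their weights. Comparing with~\eqref{eq:psi}, we see by induction on $c$ that $\psi(G)$ is the part of the last sum coming from the walks that link all components.

\paragraph{Step 2: linking walks have $s(\omega)\geq2(c-1)$.} Apply the transpositions one at a time. Each exchanges the ends of at most two edges and preserves all degrees. The current graph therefore has even degrees, and hence no bridge. So one transposition increases the number of components by at most one, and a transposition between two different components merges them. Each current component lies within one class of the links made so far. Hence at least $c-1$ of the transpositions merge components, and
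\[
c(\omega\pi)\leq c-(c-1)+\big(|\omega|-(c-1)\big).
\]
This is the claim. With $N=4m\leq K$, it gives
\begin{equation}\label{eq:KtoN}
|\psi(G)|\leq K^{c-v}(N/K)^{2(c-1)}\sum_\omega N^{-s(\omega)},
\end{equation}
where the sum now runs over all walks.

\paragraph{Step 3: the sum over all walks.} Let $\Omega=BB^T$, where $B$ is an $N\times(2N+1)$ standard Gaussian matrix. Since $N>2m-2$, Matsumoto's formula for inverse Wishart moments \cite{Mat12} states that, for all $k_1,\dots,k_{2m}\in[N]$,
\[
\E\prod_{\{h,h'\}\in\pi}(\Omega^{-1})_{k_hk_{h'}}=(-1)^m\sum_{\pi'}\Gamma_{-N}^{-1}(\pi,\pi')\prod_{\{h,h'\}\in\pi'}\mathbf 1\{k_h=k_{h'}\}.
\]
Sum this over the indices that are constant on the half-edges of each vertex, and use~\eqref{eq:walk} with $p=-N$. With $A=N\Omega^{-1}$, we get
\[
N^c\sum_\omega N^{-s(\omega)}=\E\sum_{k:V(G)\to[N]}\ \prod_{\text{edges }\{i,j\}}A_{k(i)k(j)} .
\]

The inner sum is at most $N^c\|A\|^m$. This is a case of the bound of Mingo and Speicher \cite{MS12}, and it has a short proof. By factorization, we may assume that $G$ is connected. Follow an Euler circuit, giving each visit to a vertex its own index. Write each constraint that two indices are equal as $\E[\rho_k\rho_{k'}]$, with a new vector $\rho$ of independent signs. The sum becomes an average of traces $\tr(S_1AS_2A\cdots S_mA)$, where the $S_j$ are diagonal sign matrices. Each trace is at most $N\|A\|^m$.

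Finally, $\mathbb P(\|A\|\geq15r^2)\leq r^{-N}$ for $r\geq1$, by \cite[Proposition~10.4]{HMT11}. Since $N=4m$, this gives $\E\|A\|^m\leq2\cdot15^m$. Insert this in~\eqref{eq:KtoN}. \qed

\subsection{Proof of Proposition~\ref{prop:b}}

\paragraph{Step 1: histories.} Treat the $g_{ij}$ as formal variables. For $A\subset[n]$, let $\mathcal Z_A$ be the sum of $\phi(G)g^G/G!$ over the graphs with $V(G)\cap A=\emptyset$, and let $\mathcal R_A=\mathcal Z_A/\mathcal Z_\emptyset$. By~\eqref{eq:psi}, $\mathcal Z_A$ is a sum over sets of vertex-disjoint non-empty graphs $\gamma$ avoiding $A$, each with weight $\psi(\gamma)g^\gamma/\gamma!$.

For $i\in A$, split $\mathcal Z_{A\setminus\{i\}}$ according to the graph that contains $i$, if there is one. This gives
\begin{equation}\label{eq:KS}
\mathcal R_A=\mathcal R_{A\setminus\{i\}}-\sum_{\gamma:\,V(\gamma)\cap A=\{i\}}\psi(\gamma)\frac{g^\gamma}{\gamma!}\,\mathcal R_{A\cup V(\gamma)},\qquad\mathcal R_\emptyset=1 .
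\end{equation}
In the same way, Lemma~\ref{lem:mgf} gives
\[
KF=\sum_{\gamma_0}\psi(\bar\gamma_0)\frac{g^{\gamma_0}}{\gamma_0!}\,\mathcal R_{V(\gamma_0)\cup\{1,2\}},
\]
where $\gamma_0$ either meets $\{1,2\}$ or is empty, and $\psi(\emptyset)=1$.

Iterate~\eqref{eq:KS}, always with $i=\min A$. A \emph{history} starts with a choice of $\gamma_0$ and with $A=V(\gamma_0)\cup\{1,2\}$. Each move either drops $\min A$ from $A$, or attaches a graph $\gamma_j$ that meets $A$ exactly at $\min A$ and adds its vertices to $A$. The history ends when $A$ is empty. Regard the edges of $G$ as distinguishable. We obtain the stated expansion, with
\[
b(G)=\sum(-1)^r\psi(\bar\gamma_0)\psi(\gamma_1)\cdots\psi(\gamma_r),
\]
where the sum is over the histories whose graphs $\gamma_0,\dots,\gamma_r$ partition the edges of $G$. Such a history has at most $m$ attachments and at most $m+2$ drops.

\paragraph{Step 2: the weight of a history.} Write $u=u(G)$, $q=q(G)$ and $m_j=m(\gamma_j)$. A component of $\gamma_0$ is \emph{free} if it avoids $\{1,2\}$. For $j\geq1$, a component of $\gamma_j$ is free if it avoids the vertex at which $\gamma_j$ was attached. Let $f_j$ be the number of free components of $\gamma_j$.

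Take a component of $G$ that avoids $\{1,2\}$, and the first $\gamma_j$ with an edge in it. This $\gamma_j$ has a free component there, because attachment vertices lie in $\{1,2\}$ or in earlier graphs. Hence $\sum_jf_j\geq q$. Under the Gaussian prior only the histories with all $f_j=0$ contribute, so $b(G)=0$ if $q>0$.

The rank $v(\cdot)-c(\cdot)$ is subadditive under unions of edge sets, and it does not increase when two vertices are identified. The rank of $\bar G$ is $u-q$. By Proposition~\ref{prop:psi}, the absolute weight of a history is therefore at most
\[
C^mK^{q-u}\prod_j(4m_j/K)^{2f_j}.
\]
This also holds under the Gaussian prior.

\paragraph{Step 3: counting histories.} Traverse each component of each $\gamma_j$ by an Euler circuit. A free component is started at its smallest vertex. A non-free component is started at the attachment vertex or, in $\gamma_0$, at its smallest vertex in $\{1,2\}$. List the circuits by increasing $j$. Within $\gamma_j$, put the non-free circuits first, and otherwise sort by starting vertex. Record the following data.
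\begin{itemize}
\item[(a)] The sequence of move types, which of $1$ and $2$ start a circuit of $\gamma_0$, and the positions in the list of edges at which a new circuit or a new graph begins. There are at most $C^m$ possibilities, and these data determine the $m_j$ and the $f_j$.
\item[(b)] The direction in which each edge is traversed and, at each vertex $i$, the order in which its $\delta_i/2$ outgoing edges are used. There are at most $2^m\prod_i(\delta_i/2)!\leq2^m\sqrt{\delta!}$ possibilities.
\item[(c)] For each $j$, the set of starting vertices of the free components of $\gamma_j$. There are at most $\binom m{f_j}$ possibilities.
\end{itemize}
These data determine the history. Indeed, when we replay it, we know $A$ at every move and hence the start of every circuit, and (b) gives the next edge.

Under the orthogonal prior, $4m\leq K$ and $\sum_jf_j\geq q$, so that
\[
\prod_j\binom m{f_j}\Big(\frac{4m_j}K\Big)^{2f_j}\leq\prod_j\frac{m_j^{f_j}}{f_j!}\Big(\frac{4m}K\Big)^{2f_j}\leq e^m\Big(\frac{4m}K\Big)^{2q}\leq e^m\Big(\frac{4m}K\Big)^{q}.
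\]
Under the Gaussian prior the left side equals one and $q=0$. In both cases $|b(G)|\leq C^mK^{-u}m^q\sqrt{\delta!}$. \qed

\subsection{Proof of Theorem~\ref{thm:LB}}

Fix $\delta\in(2\mathbb N)^n$ with sum $2m$, where $1\leq m\leq D/2$. Let $u$ be the number of $i\geq3$ with $\delta_i>0$, and let $S_\delta$ be the part of the sum~\eqref{eq:SW} over the $\alpha$ with row sums $\delta$.

By~\eqref{eq:convert}, the corresponding part of $F$ is $\langle T,\bigotimes_it_i^{\otimes\delta_i}\rangle/\delta!$, with $T=K^{-1}a^{2m}\sum_\pi b(\pi)\mathsf v_\pi$. Symmetrize $T$ over the half-edges of each vertex. This does not increase its norm, and the resulting tensor has $\delta!/\alpha!$ entries equal to $\kappa_\alpha$ for each $\alpha$. Thus $S_\delta\leq\|T\|^2/\delta!$. By~\eqref{eq:JM}, the row sums of $\Gamma_p$ equal $p(p+2)\cdots(p+2m-2)\leq(2p)^m$, so $\|\Gamma_p\|\leq(2p)^m$. Proposition~\ref{prop:b} now gives
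\begin{equation}\label{eq:Sdelta}
S_\delta\leq K^{-2-2u}\Big(\frac{C\Delta^4}p\Big)^m\sum_{\pi:\,b(\pi)\neq0}m^{2q(\pi)}.
\end{equation}
Under the Gaussian prior, the last sum is at most the number of pairings, hence at most $(2m)^m$. Moreover $u\leq m$.

Consider now the orthogonal prior. Given $O$, an index $i\geq3$ contributes to the numerator and to the denominator of $F$ the factor
\[
\frac1K\sum_{k=1}^K\cosh\langle t_i,\mu_k\rangle=1+\frac{a^2\|t_i\|^2}2+(\text{terms of degree at least $4$ in }t_i).
\]
The first two terms do not depend on $O$, so they cancel in the ratio. Hence $S_\delta=0$ if $\delta_i=2$ for some $i\geq3$. We may therefore assume that $\delta_i=0$ or $\delta_i\geq4$ for all $i\geq3$. In particular, $u\leq m/2$.

We claim that $\sum_\pi m^{2q(\pi)}\leq(Cm)^m$ for such a $\delta$. Reveal $\pi$ one edge at a time. Initially, the vertices $1$ and $2$ are reached. A half-edge is open if it is unpaired and its vertex is reached. At each step, reveal the partner of the first open half-edge, whose vertex becomes reached. If nothing is open, first declare the smallest unreached vertex of positive degree to be reached.

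A component avoiding $\{1,2\}$ starts with at least four open half-edges. Each step either increases their number or lowers it by two. Its last two steps thus take that number from four to two and from two to zero, and each of them has at most three possible outcomes. It follows that at most $2^m3^{2q}(2m)^{m-2q}$ pairings have $q(\pi)=q$. This proves the claim.

It remains to sum over $\delta$. Given $m$ and $u$, there are at most $C^mn^u/u!$ sequences $\delta$. For $y,U>0$, we have $\sum_{u\leq U}y^u/u!\leq e^U(1\vee y/U)^U$. Take $y=n/K^2$, with $U=m/2$ for the orthogonal prior and $U=m$ for the Gaussian prior. The terms~\eqref{eq:Sdelta} with a given $m$ then add up to at most
\[
K^{-2}\bigg[\frac{C\Delta^4}K\Big(m+\frac{\sqrt{nm}}K\Big)\bigg]^m\qquad\text{and}\qquad
K^{-2}\bigg[\frac{C\Delta^4}d\Big(m+\frac n{K^2}\Big)\bigg]^m,
\]
respectively. Both are at most $K^{-2}\theta^m$. The term $m=0$ equals $K^{-2}$, and the theorem follows. \qed

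\section{Proof of the upper bound}\label{sec:proofUB}

\subsection{Preliminaries}

\paragraph{Independent views.} For an integer $\sigma^2$, the vector $Y_i$ can be turned into $\sigma^2$ independent vectors with law $\mathcal N(X_i,\sigma^2I_d)$. To do so, draw $\sigma^2$ independent $\mathcal N(0,\sigma^2I_d)$ vectors, subtract their average from each, and add $Y_i$. We call the results \emph{views} of row $i$. A view is fresh if it has not been used before.

\paragraph{Estimating the mean of a matrix.} We use the following result of Minsker \cite[Theorem~3.1]{Min18}.

\begin{lemma}\label{lem:minsker}
Let $H_1,\dots,H_m$ be i.i.d.\ symmetric matrices of size $P$, with $\|\E H_1^2\|\leq\nu$. Let $\chi(r)=\operatorname{sign}(r)\log(1+|r|+r^2/2)$, and let $\widehat H=\frac{\nu}{m\tau}\sum_j\chi(\tau H_j/\nu)$ for some $\tau>0$. Then
\[
\mathbb P\big(\|\widehat H-\E H_1\|\geq\tau\big)\leq2P\exp\big(-m\tau^2/(2\nu)\big).
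\]
\end{lemma}

\paragraph{The lift.} Let $A$ be an operator on $E\otimes E'$ and let $\ell\geq1$. On $E^{\otimes\ell}\otimes E'^{\otimes\ell}$, define
\[
\Lift_\ell(A)=\frac1{\ell^2}\sum_{j,k=1}^\ell A_{jk},
\]
where $A_{jk}$ acts as $A$ on the $j$-th copy of $E$ and the $k$-th copy of $E'$, and as the identity elsewhere. Clearly $\|\Lift_\ell(A)\|\leq\|A\|$. Testing on $y^{\otimes\ell}\otimes z^{\otimes\ell}$ for unit vectors, and then rescaling, gives
\begin{equation}\label{eq:product}
|\langle y\otimes z,A(y\otimes z)\rangle|\leq\|\Lift_\ell(A)\|\qquad\text{whenever }\|y\|,\|z\|\leq1 .
\end{equation}
The next two lemmas are proved in the appendix. We write $\tr_E$ and $\tr_{E'}$ for the partial traces.

\begin{lemma}\label{lem:var}
Let $f,f'$ be independent random vectors in $E\otimes E'$ with the same second moment matrix $Q$. Then $H=\Lift_\ell\big((ff'^T+f'f^T)/2\big)$ satisfies
\[
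\E H^2\preceq\Big(\|Q\|+\frac{\|\tr_EQ\|+\|\tr_{E'}Q\|}\ell+\frac{\tr Q}{\ell^2}\Big)\Lift_\ell(Q).
\]
\end{lemma}

\paragraph{Rounding.} Let $V\subset(\R^d)^{\otimes\Lambda}$ have dimension between $1$ and $n$, and let $P_V$ be the projector onto $V$. Draw $(g_1,\dots,g_\Lambda)$ with density $\|P_V(g_1\otimes\cdots\otimes g_\Lambda)\|^2/\dim V$ with respect to the standard Gaussian law. Given $g_1,\dots,g_{t-1}$, the vector $g_t$ has density $g^T\Theta_tg$ with respect to $\mathcal N(0,I_d)$. The matrix $\Theta_t\succeq0$ is obtained from $P_V$ by contracting the first $t-1$ factors with $g_1,\dots,g_{t-1}$ on both sides, tracing out the last $\Lambda-t$ factors, and normalizing the trace to one.

\begin{lemma}\label{lem:round}
Let $u$ be a unit vector with $\|P_Vu^{\otimes\Lambda}\|^2\geq1/2$. With probability at least $1/(8\dim V)$, there is a $t$ such that a leading unit eigenvector of $\Theta_t$ is within distance $1/3$ of $u$ or $-u$.
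\end{lemma}

\subsection{Proof of Proposition~\ref{prop:pair}}

Put $J=\lceil\log_2(32\Lambda K)\rceil\leq\Lambda$ and $\eta'=1/(16\Lambda^3)$.

\paragraph{Step 1: splitting the two factors.} Let $\Sigma=\E[yy^T]$. We build subspaces $E=U_0\supset\dots\supset U_J$ such that the compression of $\Sigma$ to $U_j$ has norm at most $2^{-j}$. This holds for $j=0$.

Given $U_j$, let $\lambda=2^{-j}$, and let $f,f'$ be the projections of $y+\xi$ and $y+\xi'$ onto $U_j$. The matrix $H=(ff'^T+f'f^T)/2$ is an unbiased estimator of the compression, and
\[
\|\E H^2\|\leq\big\|\E[\|f'\|^2ff^T]\big\|\leq(1+s\dim E)(\lambda+s).
\]
Estimate the compression to accuracy $\lambda/8$ by Lemma~\ref{lem:minsker}, with new draws. Let $E_j$ be spanned by the eigenvectors of the estimate with eigenvalue above $3\lambda/8$, and let $U_{j+1}$ be its orthogonal complement in $U_j$. On $U_{j+1}$, the compression of $\Sigma$ has norm at most $\lambda/2$. On $E_j$, it is $\succeq(\lambda/4)I$. Since $\tr\Sigma\leq1$, we get $\dim E_j\leq4\cdot2^j$.

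Split $E'$ in the same way, using $z$. As $1/\lambda=\widetilde O(K)$, this step uses
\[
\widetilde O\big((1+s(d\vee K))(K+sK^2)\big)=\widetilde O(N(s))
\]
draws. For a heavy value, $\|P_{U_J}y\|^2\leq2K2^{-J}\leq\eta/4$, and likewise for $z$. So the part of $y\otimes z$ outside the blocks $E_j\otimes E'_k$, $0\leq j,k<J$, has squared norm at most $\eta/2$.

In each block we will find a subspace of dimension at most $C\Lambda^6K$ that misses at most $2\eta'$ of the squared norm of each heavy vector. The direct sum of these subspaces proves the proposition, because $2\eta'J^2\leq\eta/2$ and $C\Lambda^6KJ^2\leq K_1$.

\paragraph{Step 2: the rounds in one block.} Fix $j,k$, and let $\alpha=2^j\vee2^k$ and $\beta=2^j\wedge2^k$. Both are at most $32\Lambda K$. If $\alpha^2\leq K$, the block has dimension at most $16K$ and we keep all of it. Assume from now on that $\alpha^2>K$.

Let $v$, $f$ and $f'$ be the projections onto the block of $y\otimes z$, $(y+\xi)\otimes(z+\zeta)$ and $(y+\xi')\otimes(z+\zeta')$. By Step~1, the matrix $M=\E[vv^T]=\E[ff'^T]$ satisfies $M\preceq I/\alpha$ and $\tr M\leq1$. Put
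\[
\tau=\frac{\eta'^2}{12K},\qquad r_*=\Big\lceil\frac{4K}{\alpha\eta'^2}\Big\rceil,\qquad\ell=D\wedge\lceil s\alpha\rceil .
\]
We maintain a matrix $0\preceq B\preceq I$ on the block, starting from $B=I$. Each of $r_*$ rounds does the following, with lifts taken on $E_j^{\otimes\ell}\otimes E_k'^{\otimes\ell}$.
\begin{enumerate}
\item With new draws, apply Lemma~\ref{lem:minsker} to $H=\Lift_\ell\big(B(ff'^T+f'f^T)B/2\big)$. This gives $\widehat H$ with $\|\widehat H-\Lift_\ell(BMB)\|\leq\tau$.
\item Minimize $\|\Lift_\ell(B^{1/2}SB^{1/2})-\widehat H\|$ over the matrices $0\preceq S\preceq I/\alpha$ with $\tr S\leq1$, up to an additive error $\tau$. Put $A=B^{1/2}SB^{1/2}$.
\item Replace $B$ by $B-\alpha A$.
\end{enumerate}
The lifted matrices have size at most $n^{2D}$. The objective is convex and $1$-Lipschitz for the Frobenius norm, so $O(\tau^{-2})$ projected subgradient steps suffice. The running time is thus $n^{O(D)}$.

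Since $0\preceq\alpha A\preceq B$, the matrix $B$ decreases and stays positive semidefinite. Since $\tr A\leq1$, at the end we have $\tr(I-B)\leq r_*\alpha\leq C\Lambda^6K$.

The matrix $S=B^{1/2}MB^{1/2}$ is feasible and has objective value at most $\tau$. Hence $\|\Lift_\ell(A-BMB)\|\leq3\tau$. Let $v$ come from a heavy value. It is a product vector and $M\succeq vv^T/(2K)$, so~\eqref{eq:product} gives
\[
v^TAv\geq v^TBMBv-3\tau\geq\frac{(v^TBv)^2}{2K}-\frac{\eta'^2}{4K}.
\]
As long as $v^TBv>\eta'$, each round lowers $v^TBv$ by at least $\alpha\eta'^2/(4K)$. After $r_*$ rounds, we therefore have $v^TBv\leq\eta'$.

We keep the span of the eigenvectors of the final $B$ with eigenvalue at most $1/2$. Its dimension is at most $2\tr(I-B)$, and its squared distance to $v$ is at most $2v^TBv\leq2\eta'$.

\paragraph{Step 3: the number of draws.} Let $y_j$ and $z_k$ be the projections of $y$ and $z$ onto $E_j$ and $E'_k$. The conditional second moment $Q_0=\E[ff^T\mid y,z]$ satisfies
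\[
Q_0\preceq(y_jy_j^T+sI)\otimes(z_kz_k^T+sI)\preceq vv^T+3sI,
\qquad\|\E Q_0\|\leq\frac2\alpha+\frac s\beta+s^2 .
\]
Let $\beta'=\beta\wedge d$. Both factors of the block have dimension at most $4\alpha$, and the product of their dimensions is at most $16\alpha\beta'$. So $Q=BQ_0B\preceq(Bv)(Bv)^T+3sI$ has norm at most $4$, and its partial traces have norm at most $1+12s\alpha$. Also, $\tr Q\leq\tr Q_0\leq1+8s\alpha+16s^2\alpha\beta'$.

Apply Lemma~\ref{lem:var} given $(y,z)$, and then average. We obtain
\[
\|\E H^2\|\leq\nu:=C\Big(1+\frac{s\alpha}\ell+\frac{s^2\alpha\beta'}{\ell^2}\Big)\Big(\frac1\alpha+\frac s\beta+s^2\Big).
\]
The logarithm of the size of $H$ is at most $\ell\Lambda$. One round thus needs $\widetilde O(1+K^2\ell\nu)$ draws, and there are $r_*=\widetilde O(K/\alpha)$ rounds. By the choice of $\ell$, we have $\ell\leq1+s\alpha$ and $s^2\alpha\beta'/\ell\leq s\alpha+s^2\alpha\beta'/D$. Therefore
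\begin{align*}
\frac K\alpha\,\ell\nu&\leq CK\Big(\frac1\alpha+s+\frac{s^2\beta'}D\Big)\Big(\frac1\alpha+\frac s\beta+s^2\Big)\\
&\leq CK\Big(\frac1\alpha+s\Big)^2+CK\frac{s^2}D\big(2+s^2\beta'\big)
\ \leq\ C\Big(1+Ks^2+\frac{s^4K\beta'}D\Big),
\end{align*}
where the last step uses $\alpha^2>K$. Since $\beta'=\widetilde O(d\wedge K)$, the total number of draws is $\widetilde O(N(s))$. \qed

\subsection{Proof of Proposition~\ref{prop:list}}

Start from $V_0=\R$. Suppose that $V_{t-1}\subset(\R^d)^{\otimes(t-1)}$ has dimension at most $K_1$, and put $y=P_{V_{t-1}}z^{\otimes(t-1)}$. Project onto $V_{t-1}$ the tensor product of $t-1$ of the vectors of a new draw. Given $z$, the result has mean $y$, and its covariance matrix has norm at most
\[
\Big\|\big(zz^T+\tfrac s{2\Lambda}I\big)^{\otimes(t-1)}-(zz^T)^{\otimes(t-1)}\Big\|\leq\big(1+\tfrac s{2\Lambda}\big)^\Lambda-1\leq s .
\]
So $2t\leq2\Lambda$ vectors provide one draw for Proposition~\ref{prop:pair} with $E=V_{t-1}$. Let $V_t\subset V_{t-1}\otimes\R^d$ be its output. For a heavy $z$ with $\|z\|^2\geq1-\eta$,
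\[
\|P_{V_t}z^{\otimes t}\|^2\geq\|y\|^2\|z\|^2-\eta\geq\|P_{V_{t-1}}z^{\otimes(t-1)}\|^2-2\eta .
\]
Hence $u=z/\|z\|$ satisfies $\|P_{V_\Lambda}u^{\otimes\Lambda}\|^2\geq1-2\eta\Lambda=1/2$.

If $V_\Lambda=\{0\}$, there is no such $z$ and we return the empty list. Otherwise, run the experiment of Lemma~\ref{lem:round} independently $8\Lambda K_1$ times. List a leading eigenvector of each $\Theta_t$, with both signs. By~\eqref{eq:standing}, the list has at most $16\Lambda^2K_1\leq n$ elements. W.h.p., for each of the at most $2K$ relevant values $z$, it contains a point within distance $1/3+\eta\leq1/2$ of $z$.

No tensor of high order is written down. We store $V_t$ through the matrix $T_t$ of its inclusion in $V_{t-1}\otimes\R^d$, in orthonormal bases. The coordinates of $P_{V_t}(g_1\otimes\cdots\otimes g_t)$ are given by $w_0=1$ and $w_t=T_t^T(w_{t-1}\otimes g_t)$. Define $\rho_\Lambda=I$ and $\rho_{t-1}=\tr_{\R^d}(T_t\rho_tT_t^T)$. Then $\Theta_t$ is proportional to $(w_{t-1}\otimes I)^TT_t\rho_tT_t^T(w_{t-1}\otimes I)$. To sample $g_t$, choose an eigenvector of $\Theta_t$ with probability equal to its eigenvalue. Draw the coordinate along it with density proportional to $r^2e^{-r^2/2}$, and draw the other coordinates as standard Gaussians. All of this takes polynomial time. \qed

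\subsection{Proof of Theorem~\ref{thm:UB} under~\eqref{eq:condA} and~\eqref{eq:standing}}\label{sec:outer}

Create $\sigma^2=\Lambda^6$ views of each row, and put $r_0=\sigma\sqrt\Lambda$. In the analysis we let each row have infinitely many independent views of variance $\sigma^2$. We check at the end that, w.h.p., at most $\Lambda^6$ of them are used. For $c$ large, we have $\Delta\geq20\Lambda^6$.

Let $W_i$ be a fresh view of row $i$. W.h.p., for each point $o$ in a set of size at most $n^4$ chosen beforehand,
\begin{equation}\label{eq:score}
\big|\,\|W_i-o\|^2-\|W_i-X_i\|^2-\|X_i-o\|^2\big|\leq2r_0\|X_i-o\| .
\end{equation}
In particular, if the set contains a point within distance $R$ of $X_i$, then its point nearest to $W_i$ is within distance $R+2r_0$ of $X_i$.

Call $\mathcal C\subset\R^d$ an \emph{$R$-cover} if $|\mathcal C|\leq n$ and each $\mu_k$ is within distance $R$ of $\mathcal C$. One view of all the rows is, w.h.p., an $r_0\sqrt n$-cover. Given an $R$-cover with $R\geq\Delta/20$, the following stage produces a $(1-\eta/16)R$-cover.

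\paragraph{Step 1: assigning rows to centers.} Draw independent exponential variables $(h_o)_{o\in\mathcal C}$ with mean $\bar h=8r_0R$. W.h.p.\ they are all at most $\Lambda\bar h$. With a fresh view, assign row $i$ to the center $o(i)$ that minimizes $\|W_i-o\|^2-h_o$. By~\eqref{eq:score}, we have $(\|X_i-o(i)\|-r_0)^2\leq(R+r_0)^2+\Lambda\bar h$. Since $R\geq\Lambda^6$, this gives
\[
\|X_i-o(i)\|\leq R+2r_0+4\Lambda r_0\leq R':=(1+\eta/8)R .
\]

Fix a group $k$, and let $o_k$ minimize $\|\mu_k-o\|^2-h_o$. Condition on the identity of $o_k$ and on the other shifts. By memorylessness, the gap between the smallest and the second smallest of these values stochastically dominates an exponential variable of mean $\bar h$. It thus exceeds $\bar h$ with probability at least $1/e$.

For a row $i$ of the group, both $o_k$ and $o(i)$ are within distance $2R$ of $\mu_k$. By~\eqref{eq:score}, the noise changes the difference of their scores by at most $8r_0R=\bar h$. So, when the gap exceeds $\bar h$, the whole group is assigned to $o_k$. We then say that the group is \emph{intact}.

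\paragraph{Step 2: new centers.} Let $z=(X_i-o(i))/R'$, with $i$ uniform on $[n]$. This vector lies in the unit ball. Choosing $i$ at random, and centering and rescaling $2\Lambda$ fresh views of row $i$, gives one draw for Proposition~\ref{prop:list} with
\[
s=2\Lambda\sigma^2/R'^2\leq800\Lambda^7/\Delta^2\leq1 .
\]
The number of draws required is
\[
\widetilde O\Big(K^2+\frac{(d\vee K)K^2}{\Delta^4}+\frac{dK}{\Delta^2}+\frac{K^3(d\wedge K)}{D\Delta^8}\Big).
\]
By~\eqref{eq:condA}, each of the last three terms is at most $n/L_n$. For the term $dK/\Delta^2$, this uses $dK/\Delta^2\leq\sqrt{dn}/L_n$ and $d\leq n$. The power of $\Lambda$ hidden in $\widetilde O$ depends on neither $c$ nor $c_1$. If these constants are large, at most $n$ draws are needed. Let $\mathcal U$ be the resulting list.

Suppose that group $k$ is intact and that $\operatorname{dist}(\mu_k,\mathcal C)\geq(1-\eta/8)R$. Then $(\mu_k-o_k)/R'$ is a heavy value with squared norm at least $1-\eta$. So $\mathcal C+R'\mathcal U$ contains a point within distance $R'/2$ of $\mu_k$.

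Repeat Steps~1 and~2 independently $\Lambda$ times. W.h.p., each group is intact at least once. The union $\mathcal C^+$ of $\mathcal C$ and of the $\Lambda$ sets $\mathcal C+R'\mathcal U$ then has at most $n^4$ points, and each mean is within distance $(1-\eta/8)R$ of it.

\paragraph{Step 3: pruning.} For each row, keep the point of $\mathcal C^+$ nearest to a fresh view. At most $n$ points are kept, and each mean is within distance $(1-\eta/8)R+2r_0\leq(1-\eta/16)R$ of them. This completes the stage.

\paragraph{Conclusion.} After at most $\lceil32\Lambda\log n\rceil\leq\Lambda^2$ stages, we have a $(\Delta/20)$-cover. Assign each row to the center nearest to a fresh view. That center is within distance $\Delta/10$ of $X_i$. Two rows are therefore in the same group if and only if their centers are within distance $\Delta/2$.

Among $n$ uniform draws, w.h.p.\ no row is chosen more than $\Lambda$ times. Each row thus uses at most $2+\Lambda^2\big(1+\Lambda(1+2\Lambda^2)\big)\leq\Lambda^6$ views. \qed

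\subsection{Proof of Theorem~\ref{thm:UB} under~\eqref{eq:condB}}\label{sec:subsets}

We follow the same plan, with centers represented by subsets of rows. Create $\sigma^2=\Lambda^2$ views of each row, and put $\epsilon^2=\sigma^2\Lambda(1+\sqrt{d/D})$. For $S\subset[n]$, let $X_S$ be the average of the $X_i$ over $S$, and define $W_S$ likewise. Given two fresh views $W,W'$ of all the rows, let
\[
r(S,S')=\|X_S-X_{S'}\|,\qquad\widehat r(S,S')=\langle W_S-W_{S'},W'_S-W'_{S'}\rangle .
\]
Let $\mathcal C$ be a family of at most $2n\Lambda$ sets of size $D$, chosen before these views. W.h.p.,
\begin{align}
|\widehat r(S,S')-r(S,S')^2|&\leq\epsilon\,r(S,S')+\epsilon^2&&\text{for all $S,S'$ of size $D$,}\label{eq:setset}\\
|\widehat r(\{i\},S)-\omega_i-r(\{i\},S)^2|&\leq\epsilon\,r(\{i\},S)+\epsilon^2&&\text{for all $i\in[n]$ and $S\in\mathcal C$,}\label{eq:rowset}
\end{align}
where $\omega_i=\langle W_i-X_i,W'_i-X_i\rangle$ does not depend on $S$.

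To see this, recall that independent standard Gaussian vectors satisfy $|\langle Z,Z'\rangle|\leq C(\sqrt{dt}+t)$ with probability at least $1-2e^{-t}$. In~\eqref{eq:setset}, the noise in $W_S-W_{S'}$ has variance at most $2\sigma^2/D$ per coordinate. Use this bound and the Gaussian tail bound with $t=D\Lambda/C'$, for a large numerical $C'$, and take a union bound over $n^{2D}$ pairs. In~\eqref{eq:rowset}, each remaining product of two noise vectors has a factor of variance $\sigma^2/D$, and $t=\Lambda/C'$ suffices.

We maintain a family $\mathcal C$ such that each $\mu_k$ is within distance $R$ of some $X_S$ with $S\in\mathcal C$. To start, take for each $i$ the $D$ indices $j$ with the smallest values of $\widehat r(\{i\},\{j\})$. The bound~\eqref{eq:setset} holds for singletons with $\epsilon D^{1/4}$ in place of $\epsilon$. As each group has at least $D$ rows, we may start with $R=2\epsilon D^{1/4}$.

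While $R\geq10^6\epsilon$, run the following stage with two fresh views. The errors in~\eqref{eq:setset} and~\eqref{eq:rowset} are then at most $10^{-5}(r^2\vee R^2)$. For $S_0\in\mathcal C$, define the cell
\[
I(S_0)=\big\{i:\ \widehat r(\{i\},S_0)\leq\min_{S\in\mathcal C}\widehat r(\{i\},S)+0.01R^2\big\}.
\]
Each row of this cell has $\|X_i-X_{S_0}\|^2\leq1.02R^2$. Each group is contained in the cell of the center nearest to its mean.

Call a set $S$ of size $D$ \emph{outer} if $S\subset I(S_0)$ and $\widehat r(S,S_0)\geq0.98R^2$ for some $S_0\in\mathcal C$. For such a set,
\[
\frac1D\sum_{i\in S}\|X_i-X_S\|^2=\frac1D\sum_{i\in S}\|X_i-X_{S_0}\|^2-r(S,S_0)^2\leq0.05R^2 .
\]
So $X_S$ is within squared distance $0.05R^2$ of some mean. By enumeration, choose a maximal family of outer sets whose pairwise values of $\widehat r$ are at least $0.21R^2$, and add it to $\mathcal C$. Two members cannot be that close to the same mean, so at most $K$ sets are added.

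Suppose that $\mu_k$ is at squared distance at least $0.99R^2$ from all the old centers. Then any $D$ rows of group $k$ form an outer set. By maximality, $\mu_k$ is within squared distance $0.22R^2$ of a new center. We may therefore replace $R^2$ by $0.99R^2$.

After at most $\Lambda$ stages, the property holds with $R=10^6\epsilon$. With two last views, assign each row $i$ to the set $S\in\mathcal C$ that minimizes $\widehat r(\{i\},S)$. Then $\|X_i-X_S\|^2\leq1.02R^2$. By~\eqref{eq:condB}, $\Delta_*\geq5R$. Hence two rows are in the same group if and only if their sets satisfy $\widehat r\leq5R^2$. We used at most $2(\Lambda+2)\leq\sigma^2$ views and time $\mathrm{poly}(d)\,n^{O(D)}$. \qed

\subsection{Removing Assumption~\eqref{eq:standing}}\label{sec:conclusion}

Assume~\eqref{eq:condA}. Suppose first that $n<\Lambda^{c_1}K^2$. Then $\Delta^2\geq L_n\Lambda^{-c_1/2}(1+\sqrt d)$. With $D=1$, Section~\ref{sec:subsets} only requires $\Delta^2\geq C\Lambda^3(1+\sqrt d)$, so it applies when $c$ is large compared to $c_1$.

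Suppose next that $n\geq\Lambda^{c_1}K^2$ and $d>n$. Create two views $W,W'$, and let $U$ be an $n$-dimensional subspace containing the rows of $W$. Given $W$, the vectors $P_UW'_i/\sqrt2$ form a mixture in dimension $n$, with the same labels.

Let $v=\mu_k-\mu_l$ with $k\neq l$. The difference of the averages of $W$ over the groups $k$ and $l$ lies in $U$. It equals $v+\xi$, where $\xi$ is an isotropic Gaussian vector of variance at most $8K/n$ per coordinate. W.h.p., $|\langle v,\xi\rangle|\leq\|v\|^2/2$ and $\|\xi\|^2\leq8\Lambda Kd/n$. Since $\|v\|^2\geq L_nK\sqrt{d/n}$, we get
\[
\|P_Uv\|^2\geq\frac{\langle v,v+\xi\rangle^2}{\|v+\xi\|^2}\geq\frac1{16}\Big(\|v\|^2\wedge\frac{n\|v\|^4}{8\Lambda Kd}\Big)\geq\frac{L_nK}{16}.
\]
In dimension $n$, the bracket in~\eqref{eq:condA} is at most $3K$. The new mixture thus satisfies~\eqref{eq:standing}, and it satisfies~\eqref{eq:condA} with $L_n/96$ in place of $L_n$. For $c$ large, Section~\ref{sec:outer} applies to it. This completes the proof of Theorem~\ref{thm:UB}. \qed

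\appendix

\section{Technical proofs for the upper bound}

\subsection{Proof of Lemma~\ref{lem:var}}

Fix $w\in E^{\otimes\ell}\otimes E'^{\otimes\ell}$. By convexity of the squared norm and symmetry between $f$ and $f'$, it is enough to bound $\E\|\Lift_\ell(f'f^T)w\|^2$. For $e=(j,k)\in[\ell]^2$, let $w_e$ be the contraction of $w$ with $f$ in the two positions given by $e$. Then
\[
\Lift_\ell(f'f^T)w=\ell^{-2}\sum_ef'_e\otimes w_e,
\]
where $f'_e$ is $f'$ placed in those positions. Taking the expectation over $f'$ only, we claim that
\[
\big|\E_{f'}\langle f'_e\otimes w_e,\ f'_{e'}\otimes w_{e'}\rangle\big|\leq\kappa(e,e')\,\|w_e\|\,\|w_{e'}\| .
\]
Here $\kappa(e,e')$ is $\tr Q$ if $e=e'$, and $\|Q\|$ if $e$ and $e'$ share no position. It is $\|\tr_EQ\|$ if they share only the copy of $E$, and $\|\tr_{E'}Q\|$ if they share only the copy of $E'$.

Indeed, summing over the shared positions turns $Q$ into the corresponding partial trace $\widetilde Q$. The expectation is then $\sum_{a,b,c}\widetilde Q_{ab}\,w_e[b,c]\,w_{e'}[a,c]$. In this sum, $a$ indexes the positions that belong only to $e$, $b$ those that belong only to $e'$, and $c$ those that belong to neither. The claim follows by the Cauchy--Schwarz inequality.

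For each $e$, the quantity $\ell^{-2}\sum_{e'}\kappa(e,e')$ is at most the factor $\bar\kappa$ in parentheses in the lemma. Using $2\|w_e\|\|w_{e'}\|\leq\|w_e\|^2+\|w_{e'}\|^2$, we conclude that
\[
\E\|\Lift_\ell(f'f^T)w\|^2\leq\bar\kappa\,\ell^{-2}\sum_e\E\|w_e\|^2=\bar\kappa\,\langle w,\Lift_\ell(Q)w\rangle .\qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:round}}

Let $\E_0$ denote the expectation for independent standard Gaussian vectors. Write $\mathbf g=g_1\otimes\cdots\otimes g_\Lambda$, so that $\E_0[\mathbf g\mathbf g^T]=I$. Consider the two densities
\[
q=\frac{\|P_V\mathbf g\|^2}{\dim V}=\prod_tg_t^T\Theta_tg_t,\qquad q_u=\prod_t\langle u,g_t\rangle^2 .
\]
Let $w$ be the unit vector in the direction of $P_Vu^{\otimes\Lambda}$. Since $\|P_V\mathbf g\|\geq|\langle w,\mathbf g\rangle|$,
\begin{equation}\label{eq:affinity}
\E_0\sqrt{qq_u}\geq\frac{\E_0[\langle w,\mathbf g\rangle\langle u^{\otimes\Lambda},\mathbf g\rangle]}{\sqrt{\dim V}}=\frac{\langle w,u^{\otimes\Lambda}\rangle}{\sqrt{\dim V}}\geq\frac1{\sqrt{2\dim V}}.
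\end{equation}

Next, fix $\Theta\succeq0$ with trace one, and let $h=\E_0\big[|\langle u,g\rangle|\sqrt{g^T\Theta g}\big]$. The quadratic form $\Phi=g^T(\Theta-uu^T)g$ is centered. It has $\|\Phi\|_{L^2}=\sqrt2\|\Theta-uu^T\|_F$ and, by Gaussian hypercontractivity, $\|\Phi\|_{L^4}\leq3\|\Phi\|_{L^2}$. H\"older's inequality gives $\|\Phi\|_{L^1}\geq\|\Phi\|_{L^2}/9$. Writing $\Phi$ as a difference of two squares and applying the Cauchy--Schwarz inequality gives $\|\Phi\|_{L^1}\leq2\sqrt{2-2h}$. Hence
\[
h\leq1-\|\Theta-uu^T\|_F^2/324 .
\]

Let $\mathcal E$ be the event that $\|\Theta_t-uu^T\|_F\leq1/20$ for some $t$. The matrix $\Theta_t$ depends only on $g_1,\dots,g_{t-1}$. Integrating over $g_\Lambda,\dots,g_1$ in this order, we get, for $C_0$ large,
\[
\E_0\big[\sqrt{qq_u}\,\mathbf 1_{\mathcal E^c}\big]\leq\Big(1-\frac1{324\cdot400}\Big)^\Lambda\leq\frac1{\sqrt{8n}}\leq\frac1{\sqrt{8\dim V}}.
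\]
On the other hand, $\E_0[\sqrt{qq_u}\,\mathbf 1_{\mathcal E}]\leq\sqrt{\E_0[q\mathbf 1_{\mathcal E}]}$. Together with~\eqref{eq:affinity}, this shows that $\mathcal E$ has probability at least $1/(8\dim V)$ under $q$.

On $\mathcal E$, let $\widehat u$ be a leading unit eigenvector of the corresponding $\Theta_t$. Then $\widehat u^T\Theta_t\widehat u\geq u^T\Theta_tu\geq19/20$, and so $\langle\widehat u,u\rangle^2\geq9/10$. Hence $\widehat u$ is within distance $1/3$ of $u$ or $-u$. \qed

\end{document}
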